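\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\ta}{\mathbf{a}}
\newcommand{\tb}{\mathbf{b}}
\newcommand{\tm}{\mathbf{m}}
\newcommand{\tu}{\mathbf{u}}
\newcommand{\tv}{\mathbf{v}}
\newcommand{\tw}{\mathbf{w}}
\newcommand{\tx}{\mathbf{x}}
\newcommand{\tz}{\mathbf{z}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{The structure of Banach spaces with no infinite equilateral sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

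\begin{abstract}
A set is equilateral if all pairs of its distinct points are at the same distance. We prove that every Banach space with no infinite equilateral set has an equivalent norm such that
$\liminf_n(\|y+x_n\|+\|y-x_n\|)\geq 2\|y\|+\theta\inf_{n\neq m}\|x_n-x_m\|$
for a fixed $\theta>0$, all vectors $y$ and all bounded sequences $(x_n)$. Conversely, a separable space satisfying this with $\theta=1$ can be renormed to have no infinite equilateral set. It follows that a separable Banach lattice, or a space with an unconditional basis, has such a renorming if and only if it is isomorphic to an $\ell_1$-sum of finite dimensional spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $\X$ be a real Banach space. A subset of $\X$ is equilateral if $\|x-y\|$ has the same value for all pairs of its distinct elements $x,y$.

Infinite dimensional spaces contain equilateral sets of every finite size (\cite{brass, dekster}). Terenzi discovered that infinite ones may be missing, by constructing a suitable equivalent norm on $\ell_1$ (\cite{terenzi, terenzi2}). Glakousakis and Mercourakis did the same for $\ell_1$-sums of sequences of finite dimensional spaces with $1$-unconditional bases (\cite{gm}), and Koszmider and Wark did it for $\ell_1([0,1])$ (\cite{kw}). In the other direction, infinite equilateral sets exist in spaces containing $c_0$ (\cite{mv}) and in uniformly smooth spaces (\cite{foss}).

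Every infinite dimensional space has an equivalent norm with an infinite equilateral set (\cite{swan}). So the isomorphic problem behind these results is to decide which spaces have an equivalent norm with none. All the examples above are renormed $\ell_1$-sums of finite dimensional spaces, while the positive results leave most other spaces undecided.

We show that the resemblance to $\ell_1$ is forced. Put $\sep(x_n)=\inf_{n\neq m}\|x_n-x_m\|$. For $0<\theta\leq1$ call a norm \emph{$\theta$-additive} if
$$\liminf_{n\to\infty}\big(\|y+x_n\|+\|y-x_n\|\big)\geq 2\|y\|+\theta\sep(x_n)$$
for every vector $y$ and every bounded sequence $(x_n)$. This is a form of the asymptotic midpoint uniform convexity of \cite{amuc} with a linear modulus. The usual norm of $\ell_1$ is $1$-additive. Our main result is the following.

\begin{theorem}\label{main}
Suppose that a Banach space $\X$ has no infinite equilateral set. Then $\X$ has an equivalent norm which is $\theta$-additive for some $\theta>0$.
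\end{theorem}

There is no restriction on the density of $\X$. In the presence of unconditional structure the theorem gives a complete solution of the isomorphic problem.

\begin{theorem}\label{lattices}
Suppose that $\X$ is a Banach lattice, or has an unconditional decomposition into finite dimensional subspaces. Suppose that its density is at most $2^\omega$ and less than $\aleph_\omega$ (for example, $\X$ is separable). Then the following are equivalent:
\begin{enumerate}
\item $\X$ has an equivalent norm with no infinite equilateral set;
\item $\X$ is isomorphic to an $\ell_1$-sum of finite dimensional spaces.
\end{enumerate}
\end{theorem}

So in this class the spaces of Terenzi, Glakousakis--Mercourakis and Koszmider--Wark are of the only possible kind. For arbitrary spaces we have the following converse to Theorem \ref{main}. Its renorming is the one from \cite{kw}.

\begin{theorem}\label{converse}
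Suppose that the norm of $\X$ is $1$-additive and that countably many functionals separate the points of $\X$. Then $\X$ has an equivalent norm with no infinite equilateral set.
\end{theorem}

This gives examples of a new kind, including one which fails the Radon--Nikod\'ym property (Remark \ref{L1}). For general separable spaces the necessary condition and the sufficient condition differ only in the value of $\theta$. We do not know whether $\theta=1$ can always be achieved in Theorem \ref{main}.

A space with a $\theta$-additive norm has the Schur property (Lemma \ref{schur}). In particular Theorem \ref{main} excludes infinite dimensional reflexive spaces, about which Question 27(1) of \cite{kr} asks. The theorem says considerably more than this. The space $(\sum_n\ell_\infty^n(\ell_1))_{\ell_1}$ has the Schur property, even in a uniform form, and yet all its equivalent norms admit infinite equilateral sets (Remark \ref{example}).

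The proof of Theorem \ref{main} is written in terms of types, a variant of the notion of Krivine and Maurey (\cite{km}). In Section \ref{perturb} we give a criterion for perturbing a sequence to an equilateral one, in which the limiting type may change during the construction. Fixed point theorems were used to produce equilateral sets in \cite{sv, mv}, and perturbations of asymptotically equilateral weakly null sequences were used in \cite{foss}. We apply the criterion four times, and each time its failure gives a rigidity property of the norm. In Section \ref{proof} compactness of the space of types turns these local properties into an equivalent norm. Theorems \ref{lattices} and \ref{converse} are proved in Section \ref{renormings}.

\section{Preliminaries and notation}\label{prelim}

The open unit ball of $\X$ is denoted by $B$. We use the following standard facts on convex Lipschitz functions. They have subgradients everywhere. Their one-sided directional derivatives are sublinear and are the infima of the difference quotients. On $\R^n$ they are differentiable exactly where the subgradient is unique, which happens on a dense set. Limits of subgradients are subgradients, and subgradients of a restriction to an affine subspace extend to subgradients of the whole function.

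A \emph{type} is an ultrafilter on $\X$ which contains a bounded set. Types are denoted by bold letters, and points are identified with principal ultrafilters. A property holds for \emph{$\ta$-most} $x$ if it holds on a member of $\ta$. For a Lipschitz function $f$ we write $f(\ta)=\lim_{x\to\ta}f(x)$.

The type $t\ta$ is the image of $\ta$ under multiplication by $t$. The type $\ta+\tb$ is the usual sum of ultrafilters, so that
$$f(\ta+\tb)=\lim_{x\to\ta}\lim_{y\to\tb}f(x+y).$$
We write $\ta-\tb$ for $\ta+(-\tb)$. Addition is associative and $t(\ta+\tb)=t\ta+t\tb$. Points commute with all types, but addition is not commutative in general. Each occurrence of a bold letter carries its own limit, so $\ta+\ta$ is not $2\ta$ and $\ta-\ta$ is not $0$. Put
$$d(\ta)=\|\ta-\ta\|,\qquad \ta^{(n)}=\tfrac1n\ta+\dots+\tfrac1n\ta\quad(n\text{ summands}).$$

A type $\ta$ is \emph{weakly null} if $x^*(\ta)=0$ for all $x^*\in\X^*$. It is \emph{symmetric} if $f(\ta)=f(-\ta)$ for all convex Lipschitz $f$. It is \emph{regular} if it is weakly null and $\|\ta\|<d(\ta)$. Symmetric types and types of the form $\ta-\ta$ are weakly null. The following facts will be used constantly.

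\begin{enumerate}[(T1)]
\item If $f$ is convex and Lipschitz, then so is the function
$(y,t_1,\dots,t_n)\mapsto f(y+t_1\ta_1+\dots+t_n\ta_n)$. In particular $f(\ta^{(n)})\leq f(\ta)$.

\item In such an expression, deleting a weakly null summand does not increase the value, and changing the sign of a symmetric summand does not change it. For the first statement, use a subgradient to see that $g(\ta)\geq g(0)$ when $g$ is convex and Lipschitz and $\ta$ is weakly null.

\item Let $\varrho(\ta,\tb)$ be the supremum of $|f(\ta)-f(\tb)|$ over all $1$-Lipschitz $f$. This is a pseudometric. We have $\varrho(s\ta,t\ta)\leq|s-t|\|\ta\|$ and $\varrho(\ta+\tb,\ta'+\tb')\leq\varrho(\ta,\ta')+\varrho(\tb,\tb')$. If $A\in\ta$ and $\varrho(\ta,\tb)<\eta$, then $A+\eta B\in\tb$. Regularity is a $\varrho$-open condition among weakly null types.

\item By equicontinuity, the convergence of $f(y+tx)$ to $f(y+t\ta)$ as $x\to\ta$ is uniform for $y$ in a compact set.

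\item In the topology with basic open sets $\{\ta:A\in\ta\}$, the maps $\ta\mapsto f(\ta)$ are continuous and the types of norm at most $1$ form a compact set. The weakly null types and the symmetric types form closed sets.
\end{enumerate}

For a type $\tz$ put $\tau_\tz(y)=\|y-\tz\|$ and $S_\tz=\{y:\tau_\tz(y)=1\}$. Whenever a number $\rho\in(0,1)$ is fixed we write $L=2/(1-\rho)$. Suppose that $\|\tz\|\leq\rho$ and $x\in S_\tz$. Then $\|x\|<2$. By convexity, for $\kappa\geq0$ the number $\tau_\tz(\kappa x)-1$ has the sign of $\kappa-1$ and has modulus at least $(1-\rho)|\kappa-1|$. So every $y\neq0$ has a unique positive multiple $\nu_\tz(y)$ in $S_\tz$, and
\begin{equation}\label{radial}
\|\nu_\tz(y)-y\|\leq L|\tau_\tz(y)-1|.
\end{equation}
We also note that for $\|y\|\leq\rho$ and $\kappa\geq1$ the triangle inequality gives
\begin{equation}\label{push}
\|y-\kappa x\|\geq\|y-x\|+(\kappa-1)(\|y-x\|-\rho).
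\end{equation}

Two sums of nonnegative multiples of types are \emph{rearrangements} of each other if each type has the same total coefficient in both.

\begin{lemma}\label{rearr}
If $\ta$ and $\tb$ are rearrangements of each other, then
$$\limsup_{n\to\infty}d(\ta^{(n)})\leq d(\tb).$$
\end{lemma}

\begin{proof}
Let $\tb=t_1\tu_1+\dots+t_m\tu_m$ with all $t_j>0$, and let $n>2m$. The sum $\ta^{(n)}$ consists of $n$ blocks equal to $\frac1n\ta$. Choose $l\in\{0,\dots,n-m\}$ uniformly at random. For each $j\leq m$ choose an occurrence of $\tu_j$ in block $l+j$, with probability proportional to its coefficient. Give the chosen occurrences the coefficients $t_j$, and give all others the coefficient $0$. Every outcome is the type $\tb$.

The expected coefficient of an occurrence is at most $n/(n-m+1)$ times its original coefficient, with equality outside the first $m$ and the last $m$ blocks. So the expected vector of coefficients is within $O(1/n)$ of the original one in the $\ell_1$ norm. By (T1) there is $K$ such that $f(\ta^{(n)})\leq f(\tb)+K/n$ for all convex $1$-Lipschitz $f$. Applying this twice gives $d(\ta^{(n)})\leq d(\tb)+2K/n$.
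\end{proof}

\section{Perturbing types to equilateral sets}\label{perturb}

\begin{lemma}\label{criterion}
Fix $\rho\in(0,1)$. Let $\F$ be a nonempty family of pairs $(\tz,G)$, where $\tz$ is a type with $\|\tz\|\leq\rho$ and $G\subseteq\X$ is open. Suppose that for every $(\tz,G)\in\F$, every compact (possibly empty) $C\subseteq G$ and every $\varepsilon>0$ there are $(\tz',G')\in\F$, a point $x$ and vectors $b^-,b^+\in\varepsilon B$ such that
\begin{enumerate}
\item[(a)] $\varrho(\tz,\tz')<\varepsilon$ and $x\in G'\cap S_{\tz'}$;
\item[(b)] $C+[b^-,b^+]\subseteq G'$;
\item[(c$^+$)] $\|y-x\|>1$ for all $y\in(C+b^+)\cap S_{\tz'}$;
\item[(c$^-$)] $\|y-x\|<1$ for all $y\in(C+b^-)\cap S_{\tz'}$.
\end{enumerate}
Then $\X$ has an infinite equilateral set.
\end{lemma}

\begin{proof}
Start with any $(\tz_0,G_0)\in\F$ and $C_0=\emptyset$. Given $(\tz_{n-1},G_{n-1})$, a compact $C_{n-1}\subseteq G_{n-1}$ and $\varepsilon_n>0$, the hypothesis provides $(\tz_n,G_n)$, $x_n$ and $b_n^\pm$. Write $\tau_n=\tau_{\tz_n}$. By compactness there is $\sigma_n\in(0,1)$ such that $[1-\sigma_n,1+\sigma_n]x_n\subseteq G_n$ and
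\begin{equation}\label{margin}
y\in C_{n-1}+b_n^\pm,\ \ |\tau_n(y)-1|\leq\sigma_n\quad\Longrightarrow\quad\pm(\|y-x_n\|-1)>3\sigma_n.
\end{equation}
Put
$$C_n=(C_{n-1}+[b_n^-,b_n^+])\cup[1-\sigma_n,1+\sigma_n]x_n.$$
We choose the numbers $\varepsilon_n$ along the way so that $e_n=\sum_{m>n}\varepsilon_m<(1-\rho)\sigma_n/2$ for every $n\geq1$. Then $\tau_n$ converges uniformly to a function $\tau$, and $|\tau-\tau_n|\leq e_n$.

Let $b_n(t)$, $t\in[-1,1]$, be the affine parametrization of $[b_n^-,b_n^+]$ with $b_n(\pm1)=b_n^\pm$. For parameters $s_k,t_{k,n}\in[-1,1]$, where $1\leq k<n$, put
$$z_k=(1+\sigma_ks_k)x_k+\sum_{n>k}b_n(t_{k,n}).$$
Consider the map which replaces $s_k$ by $s_k-(\tau(z_k)-1)$ and $t_{k,n}$ by $t_{k,n}-(\|z_k-z_n\|-1)$, and then truncates each coordinate to $[-1,1]$. It is a continuous self-map of a Hilbert cube, so it has a fixed point. At a fixed point each subtracted quantity is zero, unless the corresponding parameter equals $\pm1$ and the quantity has the opposite sign.

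If $s_k=\pm1$, then $\pm(\tau(z_k)-1)\geq(1-\rho)\sigma_k-2e_k>0$. Hence $\tau(z_k)=1$ for all $k$.

Suppose that $t_{k,n}=\pm1$. Let $y$ be the partial sum of the series for $z_k$ up to the index $n$. Then $y\in C_{n-1}+b_n^\pm$ and $|\tau_n(y)-1|\leq2e_n<\sigma_n$. Moreover
$$\|z_k-y\|+\|z_n-x_n\|\leq2e_n+2\sigma_n<3\sigma_n.$$
So $\pm(\|z_k-z_n\|-1)>0$ by \eqref{margin}. Hence $\|z_k-z_n\|=1$ for all $k<n$.
\end{proof}

For weakly null types, condition (c$^-$) is easy to satisfy.

\begin{lemma}\label{minus}
Let $\tz$ be weakly null, let $C\subseteq\rho B$ be compact and let $\rho,s\in(0,1)$. There are $A\in\tz$ and $\eta>0$ such that {\rm(c$^-$)} holds with $b^-=sx$ whenever $x\in A+\eta B$ and $\varrho(\tz,\tz')<\eta$.
\end{lemma}

\begin{proof}
Put $\eta=s(1-\rho)/5$. By (T2) and (T4) there is $A\in\tz$ such that $\|y-x\|<\tau_\tz(y)+\eta$ and $\tau_\tz(y+sx)>\tau_\tz(y)-\eta$ for all $x\in A$ and $y\in C$. Now let $x\in A+\eta B$, $\varrho(\tz,\tz')<\eta$, $y\in C$ and $\tau_{\tz'}(y+sx)=1$. Then $\tau_\tz(y)<1+3\eta$, and so
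$$\|y+sx-x\|\leq(1-s)\|y-x\|+s\|y\|\leq(1-s)(1+5\eta)+s\rho<1.\qedhere$$
\end{proof}

\emph{From now until the end of Section \ref{proof} we assume that $\X$ has no infinite equilateral set.} Thus no family $\F$ satisfies the hypothesis of Lemma \ref{criterion}.

\begin{lemma}\label{flat}
Let $\W$ be a nonempty set of types of norm at most $\rho<1$. There are $\tm\in\W$, $A\in\tm$ and $\eta>0$ such that
$$\|(s+t)y-s\tz-t\tz\|=s+t\qquad(s,t\geq0)$$
whenever $\tz\in\W$, $\varrho(\tz,\tm)<\eta$ and $y\in(A+\eta B)\cap S_\tz$.
\end{lemma}

\begin{proof}
By the triangle inequality it is enough to consider $s=t=1$. Put
$$g_\tz(y)=2\tau_\tz(y)-\|2y-\tz-\tz\|\geq0,\qquad G_\tz=\{y:g_\tz(y)>0\}.$$
Suppose that the lemma fails. We check the hypothesis of Lemma \ref{criterion} for the pairs $(\tz,G_\tz)$ with $\tz\in\W$.

Let $C\subseteq G_\tz$ be compact and let $\varepsilon>0$. Choose $\gamma,r>0$ such that $g_\tz>\gamma$ on $C+rB$. Choose $s\in(0,1)$ such that $2s<\min(r,\varepsilon)$ and $(1\pm s)^{-1}C\subseteq C+rB$. For $y'\in C+rB$ the function
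$$\phi(t)=\|(1+t)y'-t\tz-\tz\|-(1+t)\tau_\tz(y')$$
is convex, $\phi(0)=0$ and $\phi(1)<-\gamma$. So $\phi(s)<-\gamma s$ and $\phi(-s)>\gamma s$. Taking $y'=y/(1\pm s)$ we obtain
$$\pm\big(\|y-(1\pm s)\tz\|-\tau_\tz(y\mp s\tz)\big)>\gamma s\qquad(y\in C).$$
By (T3) and (T4) there are $A\in\tz$ and $\eta\in(0,\varepsilon)$ such that for $x\in A+\eta B$ and $\varrho(\tz,\tz')<\eta$ we have $C+rB\subseteq G_{\tz'}$ and
$$\pm\big(\|(y\mp sx)-x\|-\tau_{\tz'}(y\mp sx)\big)>0\qquad(y\in C).$$
Since the lemma fails, we can find such $\tz'\in\W$ and $x$ with $x\in G_{\tz'}\cap S_{\tz'}$. Together with $b^\pm=\mp sx$ they satisfy all the conditions of Lemma \ref{criterion}, a contradiction.
\end{proof}

\begin{lemma}\label{average}
If $\tx$ is regular, then $d(\tx^{(2^k)})=d(\tx)$ for all $k$. Consequently, if a sum of nonnegative multiples of types is regular, then the value of $d$ at this sum is at most its value at any rearrangement.
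\end{lemma}

\begin{proof}
The second statement follows from the first and Lemma \ref{rearr}. It is enough to prove that $d(\tx^{(2)})=d(\tx)$, since $\tx^{(2)}$ is then regular as well. We may assume that $\|\tx\|<\rho<1=d(\tx)$. Write $\tau=\tau_\tx$ and $\tx_s=(1-s)\tx+s\tx$ for $s\in[0,1]$. Note that $\varrho(\tx_s,\tx)<2s$ for $s>0$.

Lemma \ref{flat} with $\W=\{\tx\}$ gives a set $G=A+\eta B$, where $A\in\tx$, such that
\begin{equation}\label{onlevel}
\|y-\tx_s\|=1\qquad(y\in G\cap S_\tx,\ s\in[0,1]).
\end{equation}
We may assume that $G\subseteq\rho B$. The function $\phi(s)=\tau(\tx_s)$ is convex and $\phi(0)=\phi(1)=1$. So either $\phi$ is constant or $\phi<1$ on $(0,1)$.

Suppose the latter. We check the hypothesis of Lemma \ref{criterion} for the single pair $(\tx,G)$. Given $C$ and $\varepsilon$, take $r\in(0,1)$ with $r<\varepsilon$ and $C+rB\subseteq G$. Let $A',\eta'$ be given by Lemma \ref{minus} for the coefficient $r$.

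Let $s>0$ be small, put $\gamma=(1-\phi(s))/2$, and choose $\delta>0$ with $\gamma(1-\delta-\rho)>\delta$. By \eqref{onlevel}, $\tx_s$-most $x'$ satisfy
$$x'\in(A\cap A')+2sB,\qquad\|x'\|<1,\qquad1-3s<\tau(x')<1-\gamma,$$
and $\|y-x'\|>1-\delta$ for all $y\in C\cap S_\tx$. Put $x=\nu_\tx(x')=\kappa x'$. Then $\kappa-1\geq\gamma$, so \eqref{push} gives $\|y-x\|>1$ for $y\in C\cap S_\tx$. By \eqref{radial} we have $x\in G\cap(A'+\eta'B)$ if $s$ is small enough. So $x$, $b^+=0$ and $b^-=rx$ are as required, a contradiction.

Therefore $\phi\equiv1$. If $s\geq0$ is small, then $\nu_\tx(y)\in G$ for $\tx_s$-most $y$, and $\|\nu_\tx(y)-y\|\to0$ as $y\to\tx_s$. By \eqref{onlevel} the convex function $s\mapsto\|\tx_s-\tx_{1/2}\|$ equals $1$ for all small $s\geq0$. Hence it is at least $1$ at $s=1/2$, that is, $d(\tx^{(2)})\geq1$. The reverse inequality follows from (T1).
\end{proof}

The next lemma replaces smoothness of the norm. It says that certain perturbations of a type have the same first order effect on both sides of a difference.

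\begin{lemma}\label{smooth}
Let $\tm$ be weakly null and let $\tu_0,\dots,\tu_n$ be symmetric. For $a\in\R^{n+1}$ put
$$\omega(a)=a_n\tu_n+\dots+a_0\tu_0+\tm,\qquad D(a)=d(\omega(a)).$$
Suppose that $a$ has positive coordinates, $\omega(a)$ is regular and the convex function $D$ is differentiable at $a$. For $v\in\R^{n+1}$ put
$$\tz(v)=\tfrac18\omega(a+8v)+\tfrac18\omega(a)+\dots+\tfrac18\omega(a)\qquad(8\text{ summands}).$$
Then
$$\|\tz(v)-\tz(v')\|=D(a)+\tfrac12\langle\nabla D(a),v+v'\rangle+o(|v|+|v'|).$$
\end{lemma}

\begin{proof}
Consider sixteen blocks $\omega_l=a^l_n\tu_n+\dots+a^l_0\tu_0+\lambda_l\tm$ with independent real coefficients. The function
$$H=\|\omega_1+\dots+\omega_8-\omega_9-\dots-\omega_{16}\|$$
of these coefficients is sublinear. At the point where all $a^l=a$ and all $\lambda_l=1$ its value is $8D(a)$, by Lemma \ref{average}. A subgradient of $H$ at this point is a linear functional $\sum_l(\langle\gamma^l,a^l\rangle+\mu_l\lambda_l)$ which is dominated by $H$ and equals $8D(a)$ there. It is enough to show that necessarily $\gamma^1=\gamma^9=\frac12\nabla D(a)$.

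Fix $l\leq8$. Make the blocks $l$ and $l+8$ equal to $\omega(a')$ and all other blocks zero. This gives
$$\langle\gamma^l+\gamma^{l+8},a'\rangle+\mu_l+\mu_{l+8}\leq D(a').$$
For $a'=a$ the eight left hand sides add up to $8D(a)$, so each of them equals $D(a)$. Hence
\begin{equation}\label{opposite}
\gamma^l+\gamma^{l+8}=\nabla D(a)\qquad(l\leq8).
\end{equation}

Now let $1\leq i<l<k\leq8$, $0\leq j\leq n$ and let $t>0$ be small. Make the blocks $l$ and $l+8$ equal to $\omega(a)$, the blocks $i$ and $k$ equal to $t\tu_j$, and the others zero. Since $\tu_j$ is symmetric, the value of $H$ is $d(t\tu_j+\omega(a))$. By Lemma \ref{average} this is at most $D(a+te_j)$, where $e_j$ is the $j$-th unit vector. So $\gamma^i_j+\gamma^k_j\leq\partial_jD(a)$.

If we put $t\tu_j$ in the blocks $i+8$ and $k+8$ instead, the value of $H$ is $d(\omega(a)+t\tu_j)$. In the same way we get $\gamma^{i+8}_j+\gamma^{k+8}_j\leq\partial_jD(a)$. By \eqref{opposite} both inequalities are equalities. Therefore
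$$\gamma^1+\gamma^3=\gamma^3+\gamma^5=\gamma^1+\gamma^5=\nabla D(a).$$
So $\gamma^1=\frac12\nabla D(a)$, and $\gamma^9=\frac12\nabla D(a)$ by \eqref{opposite}.
\end{proof}

\section{Proof of the main result}\label{proof}

We first obtain linear growth of the function $w\mapsto\|w+\tz-\tz\|$, at all scales and for all $\tz$ in a ball of types.

\begin{lemma}\label{key}
Suppose that $\tx$ is weakly null and $\tx^{(n)}$ is regular for some $n$. Then there are a regular type $\tm$ with $d(\tm)=1$, a set $A\in\tx$ and numbers $\eta,c>0$ such that
$$\|\sigma w+\tz-\tz\|\geq d(\tz)+c\sigma$$
for all $\sigma>0$, all $w\in A$ and all weakly null $\tz$ with $\varrho(\tz,\tm)<\eta$.
\end{lemma}

\begin{proof}
After scaling we may assume that $\|\tx^{(n)}\|<\rho<1=d(\tx^{(n)})$. Apply Lemma \ref{flat} to the set of all weakly null $\tz$ such that $d(\tz)=1$, $\|\tz\|<\rho$ and $\varrho(\tz,\tx^{(n)})<1/L$. We obtain $\tm_0$, $A_0$ and $\eta_0$, and we may assume that $G=A_0+\eta_0B\subseteq\rho B$. Let $\W$ consist of those of the above types which also satisfy $\varrho(\tz,\tm_0)<\eta_0/2$. For $\tz\in\W$, $y\in G\cap S_\tz$ and $r>0$ we have
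\begin{equation}\label{sees}
\tau_\tz(y-r\tx)\geq\tau_\tz(y-r\tx^{(n)})\geq\|y-r\tz-\tz\|-\frac rL\geq1+r-r\rho-\frac rL=1+\frac rL.
\end{equation}

Put $c_1=1/(L^2+L)$ and $c=c_1/(4L)$. Suppose that no $\tm\in\W$, $A$ and $\eta$ work for this $c$. We check the hypothesis of Lemma \ref{criterion} for the pairs $(\tz,G)$ with $\tz\in\W$.

Let $\tz$, $C$ and $\varepsilon$ be given, and write $\tau=\tau_\tz$ and $R=\|\tx\|+2$. Fix $r\in(0,1)$ such that $Rr<\varepsilon$ and $C+RrB\subseteq G$. Let $A',\eta'$ be given by Lemma \ref{minus} for the coefficient $r$. We claim that
\begin{equation}\label{implication}
y\in C,\ \ \tau(y)\geq1-c_1r\quad\Longrightarrow\quad\tau(y-r\tx)\geq1+c_1r.
\end{equation}
If $\tau(y)\geq1+c_1r$, this follows from (T2). Otherwise $\nu_\tz(y)$ is within $Lc_1r<r$ of $y$, so it lies in $G$, and \eqref{sees} gives $\tau(y-r\tx)\geq1+r/L-Lc_1r=1+c_1r$.

By (T4) choose $A\in\tx$ such that $A\subseteq RB$ and $|\tau(y-rw)-\tau(y-r\tx)|<c_1r/2$ for all $w\in A$ and $y\in C$. Let $0<\eta<\min(c_1r/2,\eta'/2,\varepsilon)$. By our assumption there are $\tz'\in\W$ with $\varrho(\tz,\tz')<\eta$, $w\in A$ and $\sigma>0$ such that
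\begin{equation}\label{small}
\|\sigma w+\tz'-\tz'\|<1+c\sigma.
\end{equation}
(We have divided $\tz'$ and $\sigma$ by $d(\tz')$ to get $\tz'\in\W$.) By convexity we may take $\sigma$ as small as we wish. Write $\tau'=\tau_{\tz'}$ and put $b^+=-rw$.

Suppose that $y\in C$ and $\tau'(y-rw)=1$. By \eqref{implication} and the choice of $A$ and $\eta$ we must have $\tau'(y)<1-c_1r/2$. Convexity along the line $y+\R w$ now gives $\tau'(y-rw-\sigma w)\geq1+c_1\sigma/2$. Hence, by (T4) and \eqref{small}, for $\tz'$-most $x'$ the point $x''=x'+\sigma w$ satisfies
$$1-R\sigma<\tau'(x'')<1+c\sigma,\qquad\|y'-x''\|>1+c_1\sigma/3\quad\text{for }y'\in(C+b^+)\cap S_{\tz'}.$$
We may also require that $x'\in(A_0+\frac12\eta_0B)\cap(A'+\eta B)$.

Put $x=\nu_{\tz'}(x'')=\kappa x''$. If $\kappa\geq1$, then (c$^+$) follows from \eqref{push}. If $\kappa<1$, then $\|x-x''\|\leq Lc\sigma=c_1\sigma/4$ by \eqref{radial}, and (c$^+$) holds again. For small $\sigma$ we have $x\in G\cap(A'+\eta'B)$. So (a), (b) and (c$^-$) hold with $b^-=rx$, a contradiction.
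\end{proof}

The maximality argument in the next proof is a variant of a theorem of Odell and Schlumprecht (\cite{os}), according to which a space with a basis contains $c_0$ if all spreading models of its normalized block sequences are isometric to $c_0$.

\begin{lemma}\label{rate}
There is $c_0>0$ such that $\|(\tu-\tu)^{(n)}\|\geq c_0\|\tu\|$ for all weakly null types $\tu$ and all $n$.
\end{lemma}

\begin{proof}
For a regular type $\tm$ let $p_\tm(w)$ be the larger of the derivatives at $0$ of the convex function $y\mapsto\|y+\tm-\tm\|$ in the directions $w$ and $-w$. This is a continuous seminorm. Let $\mathcal N$ be the compact set of all weakly null types $\tx$ such that $\|\tx\|=1$ and $p_\tm(\tx)=0$ for every regular $\tm$.

\begin{claim}
$\mathcal N$ is empty.
\end{claim}

\noindent{\it Proof of the Claim.} By Lemma \ref{key} no $\tx\in\mathcal N$ is regular. Together with (T2) this gives $\|\tx-\tx\|=1$, so $\tx-\tx\in\mathcal N$ whenever $\tx\in\mathcal N$.

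Suppose that $\mathcal N\neq\emptyset$. By compactness and Zorn's lemma there is $\tx\in\mathcal N$ for which the function $\phi(y)=\|y+\tx\|$ is maximal in the pointwise order. By (T2),
$$\|y+\tx-\tx\|\geq\max(\phi(y),\phi(-y)),$$
and by maximality the left hand side equals $\phi(y)$. So $\phi$ is even. Therefore $\phi(y+\tx)=\|y+\tx-\tx\|=\phi(y)$ and $\phi(y-\tx)=\phi(-y+\tx)=\phi(y)$ for every $y$.

Now we can choose recursively vectors $x_n$ with $\|x_n\|>1/2$ such that $\phi(\sum_{j\leq n}\pm x_j)<2$ for all $n$ and all signs. All these sums have norm less than $3$. By the Bessaga--Pe\l czy\'nski theorem (\cite{bp}), $\X$ contains an isomorphic copy of $c_0$. But every such space has an infinite equilateral set (\cite{mv}). This contradiction proves the Claim.

\medskip

By compactness there is $c_0>0$ such that every weakly null $\tu$ satisfies $p_\tm(\tu)\geq2c_0\|\tu\|$ for some regular $\tm$. Put $\tv=\tu-\tu$ and let $\sigma>0$ be so small that $\sigma\tv+\tm$ is regular. By (T2) and Lemma \ref{average},
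\begin{align*}
d(\tm)+\sigma p_\tm(\tu)&\leq\max_\pm\|\pm\sigma\tu+\tm-\tm\|\leq d(\sigma\tv+\tm)\\
&\leq d(\sigma\tv^{(n)}+\tm)\leq d(\tm)+2\sigma\|\tv^{(n)}\|.\qedhere
\end{align*}
\end{proof}

Let $\Sym$ be the compact set of all symmetric types of norm $1$. The next lemma is the main step of the proof. It gives linear growth at every point of a ball in $\X$, in all directions from a neighbourhood in $\Sym$.

\begin{lemma}\label{local}
Every $\tx\in\Sym$ has a neighbourhood $V$ in $\Sym$ for which there are a convex Lipschitz function $\psi$ on $\X$, an open ball $U\subseteq\X$ and $\delta>0$ such that
$$\psi(y+\sigma\tu)\geq\psi(y)+\delta\sigma\qquad(y\in U,\ \tu\in V,\ \sigma>0).$$
\end{lemma}

\begin{proof}
By symmetry and Lemma \ref{rate},
$$d(\tx^{(n)})=2\|\tx^{(2n)}\|=\|(\tx-\tx)^{(n)}\|\geq c_0.$$
So the norms $\|\tx^{(2^k)}\|$ decrease to a positive limit, and $\tx^{(2^k)}$ is regular for large $k$. Let $\tm$, $A$, $\eta$ and $c$ be given by Lemma \ref{key}, with $c<1$. Fix $\rho\in(\|\tm\|,1)$. Decrease $\eta$ so that all weakly null types within $\eta$ of $\tm$ are regular and have norm less than $\rho$. Put $V=\{\tu\in\Sym:A\in\tu\}$. Suppose that no $\psi$, $U$ and $\delta$ work for this $V$. We will contradict Lemma \ref{criterion}.

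A \emph{state} consists of types $\tu_0,\dots,\tu_n\in V$, a number $\lambda>0$ and vectors $a\in(0,\infty)^{n+1}$ and $v\in\R^{n+1}$ with the following properties. We use the notation of Lemma \ref{smooth}, with $\lambda\tm$ in place of $\tm$.
\begin{itemize}
\item $|\lambda-1|+\sum_ja_j<\eta$ and $D(a)=1$.
\item $D$ is differentiable at $a$, and $\langle\nabla D(a),v\rangle=0$.
\end{itemize}
States exist: take $n=0$, $v=0$, $\lambda=1$ and a small point of differentiability $a$, and then divide $a$ and $\lambda$ by $D(a)$. Such a scaling does not change the gradient. In every state
\begin{equation}\label{partials}
c\leq\partial_jD(a)\leq2\qquad(0\leq j\leq n).
\end{equation}
The upper bound is clear. For the lower bound, Lemma \ref{average}, (T2) and Lemma \ref{key} give, for small $t>0$,
$$D(a+te_j)\geq d(t\tu_j+\omega(a))\geq\|t\tu_j+\omega(a)-\omega(a)\|\geq1+ct.$$

For a state write $\tz=\tz(0)$, $\tau_w=\tau_{\tz(w)}$ and $\tau=\tau_0$. The function $\tau_w(y)$ is convex in $w$ and $1$-Lipschitz for the $\ell_1$ norm of $w$. Put
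$$G=\{y\in\rho B:\tau_{-sv}(y)<\tau(y)\text{ for some }s>0\}.$$
Let $\F$ consist of the pairs $(\tz,G)$ obtained from all states. Fix a state, a compact $C\subseteq G$ and $\varepsilon>0$. We construct the next state in three steps.

\smallskip
\noindent{\it Step 1: a point far from $C$.} By compactness and convexity there are $s_0,\gamma>0$ and $0<r<\min(1,\varepsilon)$ such that $C+rB\subseteq\rho B$ and
\begin{equation}\label{old}
\tau_{-s_0v}\leq\tau-2\gamma s_0\quad\text{on }C+rB.
\end{equation}
By convexity $\tau_{sv}\geq\tau+2\gamma s$ on $C$ for every $s>0$. Let $A',\eta'$ be given by Lemma \ref{minus} for the coefficient $r$. Fix $\beta>0$ with $\beta(1+4/c)\leq\gamma$. Next fix $\delta>0$, small in terms of $\beta$, $\gamma$, $c$ and $\rho$. Below, the constants in $O(\cdot)$ depend only on $\rho$.

By Lemma \ref{smooth} and \eqref{partials}, if $s>0$ is small enough, then $\tz(sv)$-most $x_0$ satisfy
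\begin{equation}\label{three}
|\tau(x_0)-1|<\delta s,\qquad\tau_{-sv}(x_0)<1+\delta s,\qquad\tau_{-se_0}(x_0)<1-\tfrac12cs+\delta s,
\end{equation}
and
\begin{equation}\label{far}
\|y-x_0\|>\tau(y)+\gamma s\qquad(y\in C).
\end{equation}
Since $\varrho(\tz(sv),\tz)\to0$ as $s\to0$, we can fix such $s$ and $x_0$ so that all points within $(2L+2)\delta s$ of $x_0$ belong to $\rho B\cap(A'+\eta'B)$.

\smallskip
\noindent{\it Step 2: a new direction.} Let $\mu$ be the Minkowski functional of the set $\{\tau\leq1\}$. It is convex and Lipschitz. By our assumption there are $y$ within $\delta s$ of $x_0$, $\tu\in V$ and $\sigma>0$ such that $\mu(y+\sigma\tu)<\mu(y)+\delta\sigma$. Put $x_1=y/\mu(y)=\nu_\tz(y)$. By \eqref{radial}, $\|x_1-x_0\|\leq(2L+1)\delta s$. After dividing $\sigma$ by $\mu(y)$ we have $\mu(x_1+\sigma\tu)<1+\delta\sigma$. Since $\tau\leq1+2\max(\mu-1,0)$, it follows that
\begin{equation}\label{blind}
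\tau(x_1+\sigma\tu)\leq1+2\delta\sigma.
\end{equation}

Put $\tu_{n+1}=\tu$ and $a_{n+1}=0$, and extend $D$ and $\tau_w$ to $\R^{n+2}$ accordingly. As $\tu$ is symmetric, the left hand side of \eqref{blind} is $\tau_{\sigma e_{n+1}}(x_1)$. Let $\ell$ be the directional derivative at $0$ of the function $w\mapsto\tau_w(x_1)$. By \eqref{three} and \eqref{blind},
$$\ell(-v)\leq O(\delta),\qquad\ell(-e_0)\leq-\tfrac12c+O(\delta),\qquad\ell(e_{n+1})\leq2\delta.$$
For $t\in I=[c/4,4/c]$ put $v^t=v+\beta(te_0-e_{n+1})$. Since $\ell$ is sublinear and $\delta$ is small, $\ell(-v^t)<0$ for all $t\in I$. By compactness of $I$ there are $s_1,\gamma_1>0$ such that
\begin{equation}\label{new}
\tau_{-s_1v^t}(x_1)\leq\tau(x_1)-\gamma_1\qquad(t\in I).
\end{equation}
By \eqref{old} and the choice of $\beta$, and by \eqref{far} and the smallness of $\delta$, we also have
\begin{equation}\label{kept}
\tau_{-s_0v^t}\leq\tau-\gamma s_0\ \text{ on }C+rB,\qquad\|y-x_1\|>\tau(y)+\tfrac12\gamma s\ \text{ for }y\in C.
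\end{equation}

\smallskip
\noindent{\it Step 3: the next state.} Choose a point $a'\in(0,\infty)^{n+2}$, very close to $(a,0)$, at which the extended function $D$ is differentiable. Divide $a'$ and $\lambda$ by $D(a')$. As $a'\to(a,0)$, the first $n+1$ partial derivatives at $a'$ tend to those at $a$, because the original function $D$ has a unique subgradient at $a$. So $\langle\nabla D(a'),v\rangle\to0$. By \eqref{partials}, which holds at $a'$ as well, there is $t\in I$ such that $\langle\nabla D(a'),v^t\rangle=0$.

Thus $a'$ and $v'=v^t$ define a state. Let $(\tz',G')$ be its pair. The new functions $\tau_w$ converge to the old ones as $a'\to(a,0)$, uniformly in $w$ and $y$. Also $x=\nu_{\tz'}(x_1)$ converges to $x_1$. So, if $a'$ is close enough to $(a,0)$, then $\varrho(\tz,\tz')<\min(\varepsilon,\eta')$ and $x\in\rho B\cap(A'+\eta'B)$. Moreover $x\in G'$ by \eqref{new}, while \eqref{kept} gives $C+rB\subseteq G'$ and $\|y-x\|>\tau_{\tz'}(y)$ for $y\in C$. All the conditions of Lemma \ref{criterion} hold with $b^+=0$ and $b^-=rx$. This is the required contradiction.
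\end{proof}

\noindent{\bf Theorem \ref{main}.} {\it Suppose that a Banach space $\X$ has no infinite equilateral set. Then $\X$ has an equivalent norm which is $\theta$-additive for some $\theta>0$.}

\begin{proof}
Cover $\Sym$ by finitely many neighbourhoods from Lemma \ref{local}. Let $\psi_i$ be the corresponding functions and $y_i$ the centres of the corresponding balls. Let $r$ be the least of the radii and $\delta$ the least of the constants. The function
$$\psi(b)=\sum_i\big(\psi_i(y_i+b)+\psi_i(y_i-b)\big)$$
is convex, Lipschitz and even. By Lemma \ref{local} and (T2),
$$\psi(b+\tu)\geq\psi(b)+\delta\|\tu\|\qquad(b\in rB,\ \tu\text{ symmetric}).$$

Let $q(w)$ be the supremum of $g(w)$ over all subgradients $g$ of $\psi$ at points of $rB$. This is a continuous seminorm, and $\psi(b')-\psi(b)\leq q(b'-b)$ for $b,b'\in rB$. Let $g$ be a subgradient at $b\in rB$, let $y\in\X$ and let $\tu$ be symmetric. For small $s>0$,
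$$s\,q(y+\tu)\geq\psi(b+sy+s\tu)-\psi(b)\geq\psi(b+sy)-\psi(b)+\delta s\|\tu\|\geq s\,g(y)+\delta s\|\tu\|.$$
So $q(y+\tu)\geq q(y)+\delta\|\tu\|$. Put $\tn{y}=\|y\|+q(y)$. This is a norm with $\|\cdot\|\leq\tn{\cdot}\leq M\|\cdot\|$ for some $M$, and
\begin{equation}\label{symm}
\tn{y+\tu}\geq\tn{y}+\delta\|\tu\|\qquad(y\in\X,\ \tu\text{ symmetric}).
\end{equation}

Now let $(x_n)$ be a bounded sequence whose separation in the new norm is $\sigma>0$. Let $\tx$ be any nonprincipal type containing $\{x_n:n\geq1\}$. The type $\tu=\tx-\tx$ is weakly null and $\|\tu\|\geq\sigma/M$. Put $\tv=\tu-\tu$, and let $\tw$ be a cluster point of the sequence $(\frac14\tv^{(n)})_n$. By Lemma \ref{rate}, $\|\tw\|\geq c_0\sigma/(4M)$.

Deleting the first summand of $\tv^{(n)}$ and the last summand of $-\tv^{(n)}$ gives the same type. So $\varrho(\tv^{(n)},-\tv^{(n)})\leq2\|\tu\|/n$, and $\tw$ is symmetric. Since $\tv=\tx-\tx-\tx+\tx$, (T1) and \eqref{symm} give
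$$\tfrac12\big(\tn{y+\tx}+\tn{y-\tx}\big)\geq\tn{y+\tfrac14\tv}\geq\tn{y+\tw}\geq\tn{y}+\frac{\delta c_0}{4M}\,\sigma.$$
This holds for every choice of $\tx$. So the new norm is $\theta$-additive with $\theta=\min(1,\delta c_0/(2M))$.
\end{proof}

\section{Renormings with no infinite equilateral sets}\label{renormings}

\noindent{\bf Theorem \ref{converse}.} {\it Suppose that the norm of $\X$ is $1$-additive and that countably many functionals separate the points of $\X$. Then $\X$ has an equivalent norm with no infinite equilateral set.}

\begin{proof}
Let $(x_i^*)$ be a sequence of norm one functionals which separates points. Then $Tx=(2^{-i}x_i^*(x))_i$ defines a compact injective operator $T:\X\to\ell_2$. As in \cite{kw}, put $\|x\|_T=\|x\|+\|Tx\|_2$.

Suppose that $\|x_n-x_m\|_T=1$ for all $n\neq m$. After passing to a subsequence, $Tx_n$ converges to some $z\in\ell_2$. Then the separations of the tails of $(x_n)$ in the original norm tend to $1$. Fix $k\neq l$, and apply $1$-additivity to $y=\frac12(x_k-x_l)$ and the tails of the sequence $x_n-\frac12(x_k+x_l)$. We get
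$$2-\|Tx_k-z\|_2-\|Tx_l-z\|_2\geq\|x_k-x_l\|+1=2-\|Tx_k-Tx_l\|_2.$$
So $z$ lies on the segment $[Tx_k,Tx_l]$ for all $k\neq l$. As $T$ is injective, at least three of the vectors $Tx_k-z$ are nonzero. Any two of them would be negative multiples of each other, which is impossible.
\end{proof}

\begin{lemma}\label{schur}
A Banach space with a $\theta$-additive norm has the Schur property.
\end{lemma}

\begin{proof}
Otherwise there is a normalized weakly null sequence $(x_n)$, and we may assume that $\sep(x_n)\geq1/2$. Put $t=\theta/50$ and $y_0=0$. By $\theta$-additivity we can choose $n_1<n_2<\dots$ and signs so that $y_k=y_{k-1}\pm t^kx_{n_k}$ satisfies $\|y_k\|\geq\|y_{k-1}\|+\theta t^k/5$. Let $x^*$ be a norm one functional which attains its norm at $\lim_ky_k$. Then $x^*(y_k)\geq\|y_k\|-4t^{k+1}$ and $x^*(y_{k-1})\leq\|y_{k-1}\|$. So $|x^*(x_{n_k})|\geq\theta/5-4t>0$ for all $k$, a contradiction.
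\end{proof}

The blocking argument below is of a familiar kind; compare the treatment of subspaces of $c_0(\Gamma)$ in \cite{gkl}.

\medskip
\noindent{\bf Theorem \ref{lattices}.} {\it Suppose that $\X$ is a Banach lattice, or has an unconditional decomposition into finite dimensional subspaces, and that its density is at most $2^\omega$ and less than $\aleph_\omega$. Then $\X$ has an equivalent norm with no infinite equilateral set if and only if it is isomorphic to an $\ell_1$-sum of finite dimensional spaces.}

\begin{proof}
Suppose first that $\X$ is an $\ell_1$-sum of finite dimensional spaces. Every bounded sequence in $\X$ has a subsequence $(x_n)$ which converges coordinatewise to some $z\in\X$ and for which $c=\lim_n\|x_n-z\|$ exists. Then
\begin{equation}\label{split}
\lim_n\|y\pm x_n\|=\|y\pm z\|+c\qquad\text{and}\qquad\sep(x_n)\leq2c.
\end{equation}
So the norm is $1$-additive. There are at most $2^\omega$ summands, so there is a bounded injective operator from $\X$ into $\ell_1([0,1])$. The characteristic functions of the intervals with rational end-points separate the points of $\ell_1([0,1])$ (\cite[Section 2]{kw}). So Theorem \ref{converse} applies.

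Now suppose that $\X$ has an equivalent norm with no infinite equilateral set. By Theorem \ref{main} it has an equivalent $\theta$-additive norm $\tn{\cdot}$, and by Lemma \ref{schur} it has the Schur property.

If $\X$ is a lattice, then it does not contain $c_0$, so its norm is order continuous and its order intervals are weakly compact (\cite[Sections 1.a and 1.b]{lt}). By the Schur property they are norm compact. A Banach lattice with norm compact order intervals is atomic (\cite{walsh}), and so the atoms give an unconditional basis of $\X$, possibly uncountable. Thus in both cases $\X$ has an unconditional decomposition $(\X_\gamma)_{\gamma\in\Gamma}$ into nonzero finite dimensional subspaces, and $|\Gamma|<\aleph_\omega$.

Let $M_\epsilon$, $\epsilon\in\{-1,1\}^\Gamma$, be the operators changing the signs of the coordinates, and pass to the equivalent norm $\|x\|=\sup_\epsilon\tn{M_\epsilon x}$. It is $1$-unconditional. It is also $\theta$-additive for a smaller $\theta>0$: given $y$, choose $\epsilon$ which almost attains the supremum for $y$, and apply the inequality for $\tn{\cdot}$ to $M_\epsilon y$ and $(M_\epsilon x_n)$. We write $x|E$ for the restriction of $x$ to a set $E\subseteq\Gamma$.

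\begin{claim}\label{tail}
For every finite $E\subseteq\Gamma$ and $\varepsilon\in(0,1)$ there is a finite set $\Phi(E,\varepsilon)\supseteq E$ such that
$$\|y+x\|\geq(1-\varepsilon)\|y\|+\tfrac\theta3\|x\|$$
whenever $y$ is supported in $E$ and $x$ is supported outside $\Phi(E,\varepsilon)$.
\end{claim}

\noindent{\it Proof of the Claim.} We may assume that $\|y\|=1$. The inequality is clear for $\|x\|\leq\varepsilon$. By convexity it remains to arrange that $\|y+x\|\geq1+\theta\varepsilon/3$ when $\|x\|=\varepsilon$. If no finite set does this, we find unit vectors $y_n$ supported in $E$, and vectors $x_n$ of norm $\varepsilon$ with pairwise disjoint finite supports outside $E$, such that $\|y_n+x_n\|<1+\theta\varepsilon/3$. We may assume that $y_n\to y$. Since $\sep(x_n)\geq\varepsilon$ and $\|y+x_n\|=\|y-x_n\|$, we get $\liminf_n\|y+x_n\|\geq1+\theta\varepsilon/2$. This contradiction proves the Claim.

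\medskip

We show by induction on $n$ that if $|\Gamma|\leq\aleph_n$, then $\Gamma$ has a partition $\mathcal P$ into finite sets such that
\begin{equation}\label{ellone}
\|x\|\geq\tfrac14\big(\tfrac\theta3\big)^{n+1}\sum_{\Delta\in\mathcal P}\|x|\Delta\|\qquad(x\in\X).
\end{equation}
This will complete the proof. It is enough to consider finitely supported $x$.

If $\Gamma$ is countable, write it as the union of finite sets $\emptyset=E_0\subseteq E_1\subseteq\dots$ with $E_{k+1}\supseteq\Phi(E_k,2^{-k-1})$ for $k\geq1$. Put $\Delta_k=E_k\setminus E_{k-1}$. If $x$ is supported on the sets $\Delta_k$ with $k$ of a fixed parity, then Claim \ref{tail} gives $\|x\|\geq\frac\theta6\sum_k\|x|\Delta_k\|$. By unconditionality \eqref{ellone} follows for $n=0$.

If $|\Gamma|=\aleph_{n+1}$, write $\Gamma$ as the union of a continuous increasing chain of sets $N_\alpha$ of cardinality at most $\aleph_n$, with $N_0=\emptyset$. We can arrange that $\Phi(E,2^{-k})\subseteq N_\alpha$ for all nonempty finite $E\subseteq N_\alpha$ and all $k\geq1$. By Claim \ref{tail}, $\|y+x\|\geq\|y\|+\frac\theta3\|x\|$ whenever $y$ is supported in $N_\alpha$ and $x$ is supported outside $N_\alpha$. Hence
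$$\|x\|\geq\tfrac\theta3\sum_\alpha\|x|(N_{\alpha+1}\setminus N_\alpha)\|.$$
It remains to apply the inductive hypothesis to the subspaces spanned over the sets $N_{\alpha+1}\setminus N_\alpha$.
\end{proof}

\begin{remark}\label{example}
Let $\mathcal Z=(\sum_n\ell_\infty^n(\ell_1))_{\ell_1}$, where $\ell_\infty^n(\ell_1)$ is the sum of $n$ copies of $\ell_1$ with the maximum norm. Every equivalent norm on $\mathcal Z$ admits an infinite equilateral set. Otherwise the natural unconditional basis of $\mathcal Z$ would have a partition into finite sets satisfying \eqref{ellone}. But we can pick one basis vector from each of the $n$ copies of $\ell_1$ in the $n$-th summand, all in different members of the partition, and these vectors span $\ell_\infty^n$.

On the other hand $\mathcal Z$ has the Schur property, and even the strong Schur property of \cite{br}. Indeed, choosing one copy of $\ell_1$ in each summand gives a contractive projection onto $\ell_1$. By a gliding hump argument, every bounded $\delta$-separated sequence has a subsequence which one of these projections maps to a $\delta/5$-separated sequence. So the existence of uniformly good $\ell_1$-subsequences is not enough for a renorming with no infinite equilateral set.
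\end{remark}

\begin{remark}\label{L1}
Let $\X$ be a subspace of $L_1[0,1]$ whose unit ball is relatively compact for convergence in measure. Every bounded sequence in $\X$ has a subsequence which converges almost everywhere to some $z\in L_1[0,1]$ and satisfies \eqref{split}. So the norm of $\X$ is $1$-additive, and Theorem \ref{converse} applies. Bourgain and Rosenthal constructed such a subspace which fails the Radon--Nikod\'ym property (\cite{br}). After renorming, it is a space with no infinite equilateral set which does not embed into any $\ell_1$-sum of finite dimensional spaces. Thus the structural assumption in Theorem \ref{lattices} cannot be dropped.
\end{remark}

\end{document}
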